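\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\sA}{\mathsf A}\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}\newcommand{\sE}{\mathsf E}
\newcommand{\sS}{\mathsf S}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\R}{\mathbb R}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Hyperbolic orbits without physical measures]{Hyperbolic Orbits without Physical Measures\\ in Dimensions Two and Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimensions and unstable indices in which non-zero Lyapunov exponents force a physical measure, as conjectured by Viana. On every closed connected manifold of dimension $d\ge2$, and for every $0\le u<d$ with $(d,u)\ne(2,1)$, we construct a $C^\infty$ diffeomorphism which has $u$ positive and $d-u$ negative exponents almost everywhere, but has no physical measure and no SRB measure. In the excluded case the conjecture is a theorem of Burguet. Thus that theorem does not extend to any three-manifold, and the conjecture fails for surface diffeomorphisms when both exponents are negative. For non-invertible maps we obtain examples without physical measures for every $d\geq 2$ and every $0\le u\le d$.
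\end{abstract}

\maketitle

\section{Introduction}

Viana \cite{Via} conjectured that a smooth map whose Lyapunov exponents are non-zero at Lebesgue almost every point has a physical measure. We find exactly the dimensions and indices for which this is true. After describing the results and their background, we define a class of maps of a box in Section~\ref{sec:results} and state three technical theorems about it. Section~\ref{sec:induced} studies a return map, and Sections~\ref{sec:capture}--\ref{sec:exponents} contain the proofs. Throughout, smooth means $C^\infty$.

\subsection{Overview of Results}

Call a point \emph{hyperbolic of index $u$} if all its Lyapunov exponents exist as limits, $u$ of them are positive, and the others are negative. The remaining terminology is recalled in Section~\ref{sec:background}.

\begin{maintheorem}\label{A}
Let $M$ be a closed connected manifold of dimension $d\ge2$, and let $0\le u\le d-1$ with $(d,u)\neq(2,1)$. There is a smooth diffeomorphism $f$ of $M$ such that:
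\begin{enumerate}
\item Lebesgue almost every point is hyperbolic of index $u$, with exponents which do not depend on the point;
\item $f$ is non-statistical, and so has no physical measure;
\item $f$ has no SRB measure.
\end{enumerate}
\end{maintheorem}

The range of $(d,u)$ is optimal. For $(d,u)=(2,1)$, Burguet \cite{Bur} proved that there is a physical SRB measure. The index $u=d$ cannot occur on a set of positive volume for a diffeomorphism, since $\int|\det Df^n|$ is bounded.

The main cases are $d=2$ and $d=3$. Every closed surface has a diffeomorphism with two negative exponents almost everywhere and no physical measure, in particular no sink. Every closed three-manifold has counterexamples with one positive exponent and with two.

Our second result shows that Burguet's theorem also depends on invertibility.

\begin{maintheorem}\label{B}
Let $M$ be a closed connected manifold of dimension $d\ge2$, and let $0\le u\le d$. There is a smooth map $f:M\to M$ satisfying (1) and (2) of Theorem~\ref{A}. In particular $f$ has no absolutely continuous invariant probability measure.
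\end{maintheorem}

The mechanism is as follows. One coordinate, the \emph{clock}, reads off a long prescribed itinerary in a horseshoe. The itinerary tells the other coordinates first to expand, on a Plykin attractor, and then to contract. When it ends, a flat tangency exchanges the clock with a coordinate which has just been contracted. That coordinate is known accurately enough to be given the next, longer, itinerary. The coordinates therefore take turns, and their exponents are averaged. The clock is expanded without ever spreading out, so no SRB measure is produced. The main difficulty is to make \emph{almost every} orbit behave in this way, since the two ends of the tangency could create other attractors.

\subsection{Physical Measures and Lyapunov Exponents}\label{sec:background}

\subsubsection{Definitions}
The \emph{empirical measures} of a point $p$ are $\frac1n\sum_{j<n}\delta_{f^j(p)}$. A probability measure is \emph{physical} if it is their weak-star limit for a set of points of positive volume. The map is \emph{non-statistical} if they diverge for almost every $p$. An invariant probability measure of a diffeomorphism is \emph{SRB} if it has a positive exponent almost everywhere and its conditional measures on unstable manifolds are absolutely continuous. We allow it to have zero exponents.

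The \emph{Lyapunov exponents} of $p$ are the numbers $\lim\frac1n\log\sigma_i(Df^n(p))$, where $\sigma_1\ge\dots\ge\sigma_d$ are the singular values. We require all these limits to exist and be finite. Then $\frac1n\log|Df^n(p)v|$ converges to one of them for every $v\ne0$, see \cite[Section 1]{Rue}.

\subsubsection{Existence results}
Physical measures were constructed under non-uniform expansion along a dominated bundle in \cite{ABV,ADLP}, and under recurrence to hyperbolic blocks in \cite{BO,CLP}. In dimension one the exponent alone is enough. A positive exponent on a set of positive measure gives an absolutely continuous invariant measure \cite{Del}, and a negative exponent gives a sink \cite{Ara}. Burguet \cite{Bur} proved that a smooth surface diffeomorphism has an SRB measure whenever its upper exponent is positive on a set of positive area. Buzzi, Crovisier and Sarig \cite{BCS} gave another proof. In higher dimensions, Ben Ovadia and Burguet \cite{BOB} obtain the weaker objects which they call generalized $u$-Gibbs measures.

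\subsubsection{Counterexamples}
The closest earlier work is the recent preprint \cite{Non}, which gives a counterexample to Viana's conjecture with no physical and no SRB measure. It has a three-dimensional centre-unstable bundle along which typical orbits expand, so its phase space has dimension at least four. Our results settle the lower dimensions and cover all manifolds and indices. It is conjectured in \cite{Non} that no such example has a two-dimensional centre-unstable bundle. We claim no dominated splitting for our maps, and do not address that conjecture.

\subsubsection{Wandering domains}
Divergence of averages through longer and longer stays in two regions goes back to Bowen's example, see \cite{Tak}. The idea of prescribing the itinerary of a wandering domain by small translations near a tangency is due to Colli and Vargas \cite{CV}, and was developed in \cite{KS,BB}. Returns which exchange a contracting and an expanding direction appear in \cite{GGS}, and in \cite{KLNS}, where they make exponents fail to exist. We use all of these ideas. What we add is control of the orbits outside the wandering domain, and a way of inserting expansion into it with only three coordinates.

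\section{Statement of Results}\label{sec:results}

\subsection{Horseshoes with a Flat Branch}

Let
\[
N=10^4,\qquad \eps=\frac1{20N},\qquad \Sigma=[-1,1]^{d-1},\qquad I=[-10,10],\qquad Q=\Sigma\times I .
\]
Points of $Q$ are written $(\xi,y)$, where $\xi=(x,z)\in\R\times\R^{d-2}$. We call $\xi$ the \emph{fibre coordinate} and $y$ the \emph{height}, and we use maximum norms.

For $i=-5,\dots,5$ define the \emph{lap} $I_i=[\frac i6-\frac1N,\frac i6+\frac1N]$, and let
\[
g(y)=(-1)^iN(y-i/6)\qquad\text{for }y\in I_i.
\]
The even indices are given names:
\[
\sC=-4,\qquad \sA=-2,\qquad \sE=0,\qquad \sB=2,\qquad \sS=4.
\]
Let $y_{\sB}$ be the fixed point of $g$ in $I_{\sB}$. For a finite sequence $v$ of indices, $[v]$ denotes the interval of points whose $g$-itinerary begins with $v$. A \emph{word} is a finite, possibly empty, sequence which does not contain $\sS$. For a word $w$ let
\[
J_w=[w\sS],\qquad t_w=g^{|w|+1}:J_w\to[-1,1].
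\]
Thus $t_w$ is affine with slope $\pm N^{|w|+1}$. Let $K$ be the set of points with an infinite itinerary not containing $\sS$. It has measure zero. A height which belongs neither to $K$ nor to any $J_w$ leaves the laps before reaching $I_{\sS}$, and we say that it \emph{escapes}.

Next, define numbers $e_{-5}>\dots>e_5$ by
\[
e_{-5}=\tfrac5{12},\quad e_{\sC}=y_{\sB},\quad e_{-3}=\tfrac1{12},\quad e_{\sA}=0,\quad e_i=-\tfrac1{12}-\tfrac i{1000}\ \ (i\ge-1).
\]
Given $0<\eta\le1/N$, consider the pairwise disjoint boxes
\[
R_i=(e_i,0)+\eta\Sigma\quad(i\ne\sS),\qquad R_{\sS}=\{(e_{\sS}-t/N,z):|t|\le1,\ |z|\le\eta\}.
\]
Let $T^\pm$ and $W_{\sS}$ be the parts of $R_{\sS}$ where $\pm t\ge1/2$ and $|t|\le1/4$ respectively. For $(x,z)\in R_i$ we have
\begin{equation}\label{eq:position}
\tfrac1{20}\le|x|\le\tfrac12\ \text{ if }i\ne\sA,\qquad
\operatorname{dist}\Big(x,\bigcup_jI_j\Big)\ge\tfrac1{20}\ \text{ if }i\ne\sA,\sC.
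\end{equation}

The flat branch has the profile
\[
\beta(t)=0\quad(|t|\le\tfrac12),\qquad \beta(t)=\sgn(t)\exp\Big(2-\frac{\eps}{|t|-1/2}\Big)\quad(\tfrac12<|t|\le1).
\]
We call the two intervals where $0<|\beta|<1$ the \emph{edges}. They are given by $\frac12<|t|<\frac12+\frac\eps2$, and on them
\begin{equation}\label{eq:beta}
\beta'=\omega(|\beta|)/\eps,\qquad\text{where }\omega(\rho)=\rho(2-\log\rho)^2 .
\end{equation}
On $(0,1]$ the function $\omega$ is increasing and satisfies $\omega(\rho)\ge4\rho$.

Finally we specify the itineraries. Let $n_k=k^3$. Let $\mathsf c_k=\sE$ if $\lfloor\log_2k\rfloor$ is even, and $\mathsf c_k=\sA$ otherwise. Given integers $k^2\le m_k\le n_k$, put
\[
w_k=\sB^{m_k}\sA^{n_k-m_k+k}\,\sC\,\mathsf c_k^{n_k}\sA^{n_k}\,\sC\sA^k,\qquad
Y_k=\{y\in J_{w_k}:|t_{w_k}(y)|\le\tfrac14\},\qquad X_k=\Sigma\times Y_k .
\]
Then $|w_k|=3n_k+2k+2$. In all but one of our examples $m_k=n_k$.

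Let $\mathfrak H$ be the class of smooth maps $F:Q\to\inte Q$, with almost everywhere non-zero Jacobian, which satisfy (H0)--(H3) below for some choice of the following data: the integers $m_k$; constants $\eta=N^{-q}$ and $\kappa=N^{-r}$ with integers $q\ge1$, $r\ge4$; an integer $k_0\ge20$; points $y_\pm\in I_{\pm5}$; and points $b_k\in Y_k$ with $|t_{w_k}(b_k)|\le1/8$.

\begin{description}
\item[(H0)] If $y\notin[y_-,y_+]$ then $F(\xi,y)\in X_{k_0}$. If $y\in[y_-,y_+]$ lies in no lap, then the height of $F(\xi,y)$ has modulus at least $9/10$.

\item[(H1)] For $y\in I_i$, $i\neq\sS$, there are maps $\varphi_y:\Sigma\to R_i$, with $y\mapsto\varphi_y$ constant on each $J_w\subset I_i$, such that $F(\xi,y)=(\varphi_y(\xi),g(y))$ whenever $y\in[y_-,y_+]$. For $y\in I_{\sS}$,
\[
F(x,z,y)=\big(e_{\sS}-t/N,\ \eta z,\ \beta(t)+\eta x\big),\qquad t=g(y).
\]

\item[(H2)] For $y\in I_{\sA}$, the $x$-component of $\varphi_y(x,z)$ is $\kappa x$. For $y\in[\sC\sA^m\sS]$ it is $b+\kappa x/10$, where $b=b_{m+1}$ if $m\ge k_0$ and $b=y_{\sB}$ otherwise.

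\item[(H3)] There is a finite family of \emph{tame} boxes in $\Sigma$, including $T^+$ and $T^-$, such that every $\varphi_y$ sends each tame box into a tame box by an injective $1$-Lipschitz map.
\end{description}

\subsection{Non-statistical dynamics and SRB measures}

We say that a point is \emph{captured} if its forward orbit meets $X_k$ for some $k\ge k_0$.

\begin{thm}\label{thm:capture}
Let $F\in\mathfrak H$. Almost every point of $Q$ is captured, and the empirical measures of every captured point diverge.
\end{thm}

\begin{thm}\label{thm:srb}
If $F\in\mathfrak H$ is the restriction of a smooth diffeomorphism $f$ of a closed manifold, then no SRB measure of $f$ gives positive mass to $Q$.
\end{thm}

\subsection{Lyapunov exponents}

The conditions above leave the fibre maps over $I_{\sE}$ and $I_{\sB}$ free outside the tame boxes. This is enough to prescribe the index.

\begin{thm}\label{thm:exponents}
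For $d\ge2$ and $0\le u\le d$ there is $F\in\mathfrak H$ such that almost every point of $\bigcup_{k\ge k_0}X_k$ is hyperbolic of index $u$, with exponents independent of the point. If $u<d$ and $(d,u)\ne(2,1)$, then $F$ can be taken to be an orientation preserving embedding.
\end{thm}

We use the \emph{disc theorem} \cite[Chapter 8]{Hir} in the following form. Let $n\ge2$, and take finitely many disjoint compact convex bodies in $\R^n$. Any two orientation preserving smooth embeddings of their union into a connected open set $U\subset\R^n$ differ by a compactly supported diffeomorphism of $U$.

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Take a Morse function on $M$ with exactly one local minimum, and a metric which is Euclidean in a Morse chart there. Rescale the chart so that it contains $Q$. The time-one map $f_0$ of the negative gradient flow sends $Q$ into $\inte Q$. Almost every $f_0$-orbit enters $Q$, and those which do not converge to one of finitely many fixed points.

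Let $F$ be given by Theorem~\ref{thm:exponents}. If $F$ is an orientation preserving embedding, the disc theorem gives a diffeomorphism $\Psi$, supported in $\inte Q$, with $\Psi\circ f_0=F$ on $Q$. Otherwise take a smooth map $\Psi$ with these two properties and with $\Psi(Q)\subset Q$. By transversality we may assume that its Jacobian is almost everywhere non-zero.

Put $f=\Psi\circ f_0$. Its orbits agree with those of $f_0$ until they enter $Q$, and follow $F$ afterwards. Preimages of null sets are null, and $Df$ is invertible along almost every orbit. So Theorems~\ref{thm:capture} and~\ref{thm:exponents} give (1) and (2). Outside $Q$ an invariant measure is carried by finitely many points, while SRB measures have no atoms. Hence Theorem~\ref{thm:srb} gives (3). The last assertion of Theorem~\ref{B} follows from (2) and Birkhoff's theorem.
\end{proof}

\begin{rem}
Burguet conjectured in \cite[Introduction]{Bur} that, if $k$-volumes grow exponentially faster than $(k-1)$-volumes on a set of positive measure, with non-negative rates, then some ergodic measure has at least $k$ positive exponents and entropy at least the sum of the $k$ smallest of them. For $d=3$ and $k=2$, Ruelle's inequality for $f$ and $f^{-1}$ shows that such a measure satisfies Pesin's formula. It is then SRB by \cite{LY}. So the case $(d,u)=(3,2)$ of Theorem~\ref{A} shows that this conjecture already fails in dimension three.
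\end{rem}

\section{The Induced Map}\label{sec:induced}

Fix $F\in\mathfrak H$. We study the returns to $\Sigma\times I_{\sS}$, which we call \emph{visits}.

\subsection{Safe heights}

By (H0), all the heights along an orbit which is not captured lie in $[y_-,y_+]$ and in the laps. They therefore follow $g$ between visits. Call a height $y$ \emph{safe} if it escapes, or if $y\in[\sE^\ell]$ and $g^\ell(y)\in Y_k$ for some $\ell\ge0$ and $k\ge k_0$. Every point with a safe height is captured. Moreover,
\begin{equation}\label{eq:safe}
\text{if $y\in J_w$ is safe, then }|t_w(y)|\le1/4 .
\end{equation}

For a word $w$, let $\varphi_w$ be the composition of the $|w|$ fibre maps along the orbit of any $y\in J_w$. For $\zeta\in R_{\sS}$, let $h_w(\zeta)$ be $\eta$ times the $x$-coordinate of $\varphi_w(\zeta)$. Suppose that an orbit leaves a visit with fibre coordinate $\zeta$, reads $w$, and makes its next visit with $g(y)=t$. By (H1), its height one step later is $\beta(t)+h_w(\zeta)$.

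\begin{prop}\label{prop:safe}
For every word $w$ there is $\rho_w>0$ such that:
\begin{enumerate}
\item for all $\zeta\in R_{\sS}$, every height within $\rho_w$ of $h_w(\zeta)$ is safe;
\item $|h_w(\zeta)-h_w(\zeta')|\le100\rho_w|\zeta-\zeta'|$ if $\zeta,\zeta'$ both lie in $T^+$ or both lie in $T^-$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $w=w'\sA^m$, where $w'$ does not end in $\sA$, and put $\ell=q+rm$. If $|s|\le1$, then $N^{-\ell}s\in[\sE^\ell]$ and $g^\ell(N^{-\ell}s)=s$.

Suppose first that $w'$ does not end in $\sC$. After $w'$ has been read, the fibre coordinate $(x_0,z_0)$ lies in some $R_i$ with $i\ne\sA,\sC$, and $h_w(\zeta)=N^{-\ell}x_0$. Take $\rho_w=N^{-\ell}/40$. By \eqref{eq:position}, all the heights in (1) escape.

Otherwise $w=w''\sA^{m'}\sC\sA^m$, where $w''$ does not end in $\sA$. Let $x_0$ be the $x$-coordinate after $w''$ has been read. By (H2),
\[
h_w(\zeta)=N^{-\ell}\big(b+N^{-j}x_0/10\big),\qquad j=r(m'+1).
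\]
Take $\rho_w=N^{-\ell-j}/1000$. By \eqref{eq:position}, $g^\ell$ sends each height in (1) to a point
\[
y=b+N^{-j}\tau\qquad\text{with }\tfrac1{250}\le|\tau|\le\tfrac1{10}.
\]
If $m\ge k_0$ and $j\ge|w_{m+1}|+1$, then $y\in Y_{m+1}$, because $\frac18+\frac1{10}<\frac14$. In the other cases $g^i(b)$ lies in a lap for all $i\le j$, and this lap is not $I_{\sS}$ for $i<j$. Let $i\le j$, and suppose that $y$ and $b$ have used the same laps before time $i$. Then $|g^i(y)-g^i(b)|=N^{i-j}|\tau|$, which is less than the distance between two laps. So $g^i(y)$ is in the same lap as $g^i(b)$ or in none. For $i=j$ the distance exceeds the length of a lap. Hence $y$ escapes, and (1) is proved.

In both cases (H3) shows that $x_0$ is a $1$-Lipschitz function of $\zeta\in T^\pm$. This gives (2).
\end{proof}

\subsection{Captured orbits}

\begin{lem}\label{lem:cycle}
Let $k\ge k_0$. Every point of $X_k$ has the itinerary $w_k\sS\,\sE^{q+rk}$, of length $\tau_k=3n_k+O(k)$, and $F^{\tau_k}(X_k)\subset X_{k+1}$. No point of $X_k$ returns to $X_k$.
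\end{lem}

\begin{proof}
The itinerary uses only even laps, which lie in $[y_-,y_+]$. At the visit we have $|t|\le1/4$, so $\beta(t)=0$. Before the final block $\sA^{n_k}\sC\sA^k$ is read, the $x$-coordinate has modulus at most $1$. By (H2), the height at time $\tau_k$ is therefore within $N^{-4n_k}/10$ of $b_{k+1}$. Since $4n_k\ge|w_{k+1}|+1$ for $k\ge20$, this height lies in $Y_{k+1}$.

All later heights lie in intervals $J_v$, where $v$ is a proper suffix of $w_k$ or a suffix of some $\sE^\ell w_{k'}$ with $k'>k$. None of these words equals $w_k$, which ends in $\sC\sA^k$.
\end{proof}

We call the passage from $X_k$ to $X_{k+1}$ the \emph{$k$-th cycle}.

\section{Proof of Theorem \ref{thm:capture}}\label{sec:capture}

We first show that an orbit which keeps making visits can avoid capture only by using the edges. We then show that such orbits form a null set, and finally compute the statistics of the captured ones.

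\subsection{Orbits through the edges}

Consider an orbit which is not captured and makes infinitely many visits $p_i=(\xi_i,y_i)$, listed consecutively. Put $t_i=g(y_i)$. Let $\zeta_{i+1}\in R_{\sS}$ be the fibre coordinate of $F(p_i)$, and let $v_i$ be the word read between $p_i$ and $p_{i+1}$. At every visit which has a predecessor,
\begin{equation}\label{eq:return}
\xi_i=\varphi_{v_{i-1}}(\zeta_i),\qquad t_{i+1}=t_{v_i}\big(\beta(t_i)+h_{v_{i-1}}(\zeta_i)\big).
\end{equation}
The height $\beta(t_i)+h_{v_{i-1}}(\zeta_i)$ is not safe and lies in $[y_-,y_+]$. Since $|h_{v_{i-1}}|\le\eta$, Proposition~\ref{prop:safe} gives
\begin{equation}\label{eq:lower1}
\rho_{v_{i-1}}<|\beta(t_i)|<1 .
\end{equation}
Thus $t_i$ lies in an edge, and $\zeta_{i+1}\in T^+\cup T^-$.

The number $t_{i+1}$ also lies in an edge. By \eqref{eq:safe}, no height within $N^{-|v_i|-1}/4$ of $\beta(t_i)+h_{v_{i-1}}(\zeta_i)$ is safe. But $h_{v_{i-1}}(\zeta_i)$ is safe, so
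\begin{equation}\label{eq:lower2}
|\beta(t_i)|\ge N^{-|v_i|-1}/4 .
\end{equation}

For two such orbits write $a_i=|\zeta_i-\zeta_i'|$ and $\delta_i=|t_i-t_i'|$.

\begin{lem}\label{lem:cone}
Suppose that the two orbits use the same edges and the same words at the visits $i-1$ and $i$. Then $a_{i+1}\le\max(a_i,\delta_i)/N$. If moreover $a_i\le\delta_i$, then
\[
\delta_{i+1}\ \ge\ \frac{N^{|v_i|+1}\omega(\rho)}{2\eps}\,\delta_i\ \ge\ \delta_i\ \ge\ a_{i+1},
\qquad\text{where }\rho=\min(|\beta(t_i)|,|\beta(t_i')|).
\]
\end{lem}

\begin{proof}
By (H3) we have $|\xi_i-\xi_i'|\le a_i$, so the first assertion follows from (H1). By \eqref{eq:beta}, $\beta'\ge\omega(\rho)/\eps$ between $t_i$ and $t_i'$. Hence \eqref{eq:return}, \eqref{eq:lower1} and Proposition~\ref{prop:safe}(2) give
\[
\delta_{i+1}\ge N^{|v_i|+1}\big(\omega(\rho)\delta_i/\eps-100\rho\, a_i\big).
\]
Now $100\rho\le25\,\omega(\rho)\le\omega(\rho)/(2\eps)$, and $N^{|v_i|+1}\omega(\rho)\ge1$ by \eqref{eq:lower2}.
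\end{proof}

\subsection{A covering estimate}

\begin{prop}\label{prop:null}
Consider a family of orbits as above, with visits $(p_i)_{i\ge-1}$. Suppose that all the numbers $t_{-1}$ lie in the same edge, that all the words $v_{-1}$ agree, and that $a_0\le\delta_0$ for any two of the orbits. Then the set of their points $p_0$ has zero one-dimensional Hausdorff measure.
\end{prop}

\begin{proof}
Since $|\xi_0-\xi_0'|\le a_0\le\delta_0$, it is enough to show that the numbers $t_0$ form a null set. Give the $i$-th visit the label $(\sgn t_i,j,v_i)$, where $j\ge0$ is defined by $N^{-j-1}<|\beta(t_i)|\le N^{-j}$. By \eqref{eq:lower2}, we can write $|v_i|+1=j+l$ with $l\ge0$.

Fix the labels of the visits $0,\dots,i-1$, and fix $j$. The diameter of $R_{\sS}$ is $2/N$. So, by Proposition~\ref{prop:safe}(2) and \eqref{eq:lower1}, the values $h_{v_{i-1}}(\zeta_i)$ differ by at most $N^{-j}$. The heights of the points $F(p_i)$ therefore differ by at most $3N^{-j}$. During the first $j-1$ iterates of $g$ they stay within $3/N$ of each other, so the first $j$ symbols of $v_i\sS$ are determined. For each $l$ there are thus at most $11^l$ choices of $v_i$.

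Suppose that two orbits have the same labels up to and including the $i$-th. By induction, Lemma~\ref{lem:cone} gives $a_i\le\delta_i$. Since $\omega(N^{-j-1})\ge N^{-j-1}(j+1)^2$, it also gives
\[
\delta_i\le 2\eps N^{1-l}(j+1)^{-2}\,\delta_{i+1}.
\]
The sum of these factors over all possible $i$-th labels is at most
\[
2\cdot2\eps N\sum_{j\ge0}\frac1{(j+1)^2}\sum_{l\ge0}\Big(\frac{11}N\Big)^l<\frac12 .
\]
Group the orbits according to their first $n$ labels. As $\delta_n\le2$, this covers the numbers $t_0$ by countably many intervals of total length at most $2\cdot2^{-n}$.
\end{proof}

\subsection{Concluding the proof}

\begin{proof}[Proof of Theorem \ref{thm:capture}]
An orbit which is not captured and makes finitely many visits enters the null set $\Sigma\times K$. If it makes infinitely many, call its third visit $p_0$, so that $t_{-1}$ lies in an edge. There are countably many choices for this edge and for $v_{-1}$. Fix one. If two such orbits have the same $\xi_0$, then $a_0=0$ by the injectivity in (H3). By Proposition~\ref{prop:null} and Fubini's theorem, the possible points $p_0$ form a null set. Preimages of null sets are null, so almost every point is captured.

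Now take a continuous function which equals $1$ on $\Sigma\times I_{\sE}$ and $0$ over the other laps. Its sum along the $k$-th cycle is $n_k+O(k)$ if $\lfloor\log_2k\rfloor$ is even, and $O(k)$ otherwise. The sum of $n_k$ over $2^m\le k<2^{m+1}$ is asymptotic to a constant times $16^m$. So the time average at the end of cycle $2^{m+1}-1$ tends to $16/51$ along even $m$, and to $1/51$ along odd $m$.
\end{proof}

\section{Proof of Theorem \ref{thm:srb}}\label{sec:srb}

Suppose that $\mu$ is an SRB measure with $\mu(Q)>0$. Absolute continuity of the conditional measures has the following consequence.
\begin{itemize}
\item[$(*)$] For every Borel set $X$ and $\mu$-almost every $p\in X$, the set $X$ has positive leaf volume in every neighbourhood of $p$ in $W^u(p)$.
\end{itemize}
By Lemma~\ref{lem:cycle} and Poincar\'e recurrence, $\mu(X_k)=0$ for $k\ge k_0$. So the full orbit of $\mu$-almost every point of $Q$ stays in $Q$ and is not captured. There are two cases.

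\medskip\noindent\textbf{1)} $\mu(\Sigma\times I_{\sS})=0$. Then $\mu(\Sigma\times K)>0$. Along a typical orbit in this set, the $y$-component of a tangent vector is multiplied by $\pm N$ at each step. Thus all vectors with non-positive exponent are tangent to the fibre, and the complementary space $T_pW^u(p)$ is not. The height is therefore a submersion on $W^u(p)$ near $p$. As $K$ is null, this contradicts $(*)$ for $X=\Sigma\times K$.

\medskip\noindent\textbf{2)} $\mu(\Sigma\times I_{\sS})>0$. Let $X$ be the set of points of $\Sigma\times I_{\sS}$ which are not captured and have a two-sided sequence of visits $(p_i)_{i\in\mathbb Z}$. Then $\mu(X)>0$. All these visits have predecessors, and so use the edges.

Take a typical $p\in X$. Choose a neighbourhood $U$ of $p$ in $W^u(p)$ all of whose backward images have diameter less than $1/N$. Any two points of $X\cap U$ use the same laps and the same edges at all non-positive times.

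We claim that they satisfy $a_0\le\delta_0$. If not, Lemma~\ref{lem:cone} gives $a_i>\delta_i$ for all $i\le0$, and then $a_0\le N^{-n}a_{-n}$ for all $n$. This forces $a_0=0$, which is impossible as $a_0>\delta_0$. Proposition~\ref{prop:null} now shows that $X\cap U$ has zero one-dimensional Hausdorff measure, and hence zero leaf volume. This again contradicts $(*)$. \qed

\section{Proof of Theorem \ref{thm:exponents}}\label{sec:exponents}

In Section~\ref{sec:construction} we assemble $F$ from its fibre maps, and treat $u=0$. In Sections~\ref{sec:plykin}--\ref{sec:rates} we treat the other embeddings, and in Section~\ref{sec:noninv} the non-invertible maps. We take $m_k=n_k$, and let $b_k$ be the midpoint of $Y_k$, unless stated otherwise.

\subsection{Construction of $F$}\label{sec:construction}

\subsubsection{The horseshoe}
Let $I'$ be the convex hull of the laps. Define an arc $\Gamma:I'\to(-1,1)\times(-10,10)$ on the laps by
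\[
\Gamma(y)=(e_i,g(y))\ \text{ on }I_i,\ i\ne\sS,\qquad
\Gamma(y)=\big(e_{\sS}-g(y)/N,\ \beta(g(y))\big)\ \text{ on }I_{\sS}.
\]
These pieces go alternately down and up, and are ordered from right to left. We can therefore join them smoothly so that $\Gamma_1'<0$ and $|\Gamma_2|\ge1$ between the laps. Then $\Gamma$ is an embedding.

Put $V=((-1)^i,0)$ on $I_i$ for $i\ne\sS$, and $V=(0,1)$ on $I_{\sS}$. Then $\det(V,\Gamma')>0$. This condition is convex in $V$, so we can extend $V$ smoothly to $I'$ while keeping it. Define
\[
\Phi(x,z,y)=\big(\Gamma_1(y)+\eta xV_1(y),\ \eta z,\ \Gamma_2(y)+\eta xV_2(y)\big).
\]
Fix $\eta=N^{-q}$ so small that $\eta|V|\le1/10$ and $\Phi$ is an orientation preserving embedding of $\Sigma\times I'$ into $\inte Q$.

\subsubsection{The fibre maps}
Choose disjoint cubes $T_{\sE},W_{\sE}\subset\inte R_{\sE}$, and a cube $T_{\sB}\subset\inte R_{\sB}$. The tame boxes will be $T^\pm$, $T_{\sE}$, $T_{\sB}$ and the $R_i$ with $i\ne\sE,\sB,\sS$.

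Let $\Lambda$ be a diagonal matrix with entries in $(0,\eta/2]$, whose $x$-entry is $\kappa=N^{-r}$, $r\ge4$. Put
\[
\varphi_{\sA}(\xi)=\Lambda\xi,\qquad \varphi_{\sC}(\xi)=(y_{\sB},0)+\Lambda\xi/10,\qquad \varphi_i(x,z)=(e_i-\eta x,\eta z)\quad(i\text{ odd}).
\]
For $i=\sE,\sB$ we shall choose smooth maps $\varphi_i:\Sigma\to\inte R_i$, with almost everywhere non-zero Jacobian, such that
\begin{equation}\label{eq:tame}
\text{on each tame box, $\varphi_i$ is affine with linear part $\Lambda$ and takes values in $\inte T_i$.}
\end{equation}

We then perturb $\varphi_{\sC}$ and $\varphi_{\sB}$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[-\frac1N,\frac1N]$ and supported in $(-\frac1{100},\frac1{100})$. For a non-empty word $v$ and an index $i$, let $\chi_{vi}(y)=\chi(g^{|v|}(y)-i/6)$ on $[v]$, and $\chi_{vi}=0$ elsewhere. This smooth function equals $1$ on $[vi]$, and the rest of its support consists of escaping heights. Its $C^s$ norm is $O(N^{s|v|})$. Define
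\begin{align*}
\varphi_y&=\varphi_{\sC}+\sum_{k\ge k_0}\chi_{\sC\sA^k\sS}(y)\,(b_{k+1}-y_{\sB},0)&&\text{for }y\in I_{\sC},\\
\varphi_y&=\Big(\mathrm{Id}+\sum_{k\ge k_0}\chi_{\sB\sA^k\sC}(y)\,\theta_k\,\mathcal N\Big)\circ\varphi_{\sB}&&\text{for }y\in I_{\sB},
\end{align*}
and $\varphi_y=\varphi_i$ on the other laps $I_i$, $i\neq\sS$. Here $\theta_k\in[0,N^{-k^2}]$, and the matrix $\mathcal N$ is either zero or has a single non-zero entry, equal to $1$ and off the diagonal.

Since $w_k$ begins with $\sB^{k^2}$, we have $|b_k-y_{\sB}|\le2N^{-k^2}$. Both sums therefore converge in every $C^s$ norm. They are constant on each $J_w$ and vanish near the ends of the laps. We choose $k_0$ last, so large that $\varphi_y(\Sigma)\subset R_i$ for $y\in I_i$, and that (H3) holds, for all admissible $\theta_k$ and $b_k$.

\subsubsection{Gluing}
For $y\in I_i$, $i\ne\sS$, define $\psi_y:\Sigma\to\Sigma$ by $\Phi(\psi_y(\xi),y)=(\varphi_y(\xi),g(y))$. On $I_{\sS}$ put $\psi_y=\mathrm{Id}$. We extend this to a smooth family over $I'$ as follows.

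If $\varphi_{\sE}$ and $\varphi_{\sB}$ are orientation preserving embeddings, then so are all these $\psi_y$, and we interpolate through such embeddings. This is possible because each can be deformed to a small linear map, and $GL^+(d-1)$ is connected. Otherwise we interpolate linearly, with a strictly monotone weight which is flat at the endpoints. For almost every $\xi$ the Jacobian is then a non-zero polynomial in the weight, so it vanishes only on a null set.

Let $y_\pm\in I_{\pm5}$ satisfy $g(y_\pm)=b_{k_0}$. Take an increasing smooth embedding $\iota:I\to I'$ which is the identity on $[y_-,y_+]$, and which sends the rest of $I$ so close to $y_\pm$ that $g\circ\iota$ maps it into $Y_{k_0}$. Then
\[
F(\xi,y)=\Phi\big(\psi_{\iota(y)}(\xi),\iota(y)\big)
\]
belongs to $\mathfrak H$. It is an orientation preserving embedding whenever $\varphi_{\sE}$ and $\varphi_{\sB}$ are.

\subsubsection{The case $u=0$}
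Take $\Lambda=\kappa\,\mathrm{Id}$ with $\kappa$ small, and $\mathcal N=0$. For $i=\sE,\sB$ let $\varphi_i:\Sigma\to\inte T_i$ be affine with linear part $\Lambda$. Up to factors $e^{O(k)}$, the derivative of the $k$-th cycle acts by
\[
\partial_x\mapsto\kappa^{3n_k}\partial_y,\qquad \partial_y\mapsto-N^{3n_k}\partial_x,\qquad \partial_z\mapsto\kappa^{3n_k}\partial_z .
\]
The sums of $n_k$ over even and over odd $k$ are asymptotic to each other, and each cycle is negligible compared with the time elapsed. So the exponents are $\frac12\log(\kappa N)$, twice, and $\log\kappa$, with multiplicity $d-2$. All are negative, which proves the theorem for $u=0$.

\subsection{A Plykin attractor with constant rates}\label{sec:plykin}

We need a version of Plykin's attractor \cite{Ply} on which all orbits have the same exponents.

\begin{lem}\label{lem:plykin}
For arbitrarily large $\lambda$ there are an orientation preserving smooth embedding $P$ of the closed unit disc $\Delta$ into its interior, and a compact set $\mathcal R\subset\Delta$, with the following properties. The set $\mathcal R$ is a neighbourhood of $\partial\Delta$ in $\Delta$, and $P(\mathcal R)\subset\mathcal R$. In a continuous frame on $\mathcal R$, defined up to sign,
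\[
DP=\pm\begin{pmatrix}\lambda&0\\ *&1/(2\lambda)\end{pmatrix}.
\]
\end{lem}

\begin{proof}
The automorphism $L=\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ of $\mathbb T^2$ fixes the four points of order at most two. Around each of them use orthonormal coordinates $(a,s)$ along the unstable and stable directions. The four squares $|a|,|s|\le1/10$ are disjoint.

Let $\vartheta\ge0$ be a smooth even function supported in $(-1,1)$, with $\vartheta(0)>0$. For $0<\delta\le1/10$, let $\nu_\delta=c\,\vartheta(10a)\vartheta(s/\delta)/\delta$ in the squares and $\nu_\delta=0$ elsewhere. The constant $c$, which does not depend on $\delta$, is chosen so that $\nu_\delta$ has mean one. The stable direction has quadratic irrational slope, so Fourier series give a smooth odd solution of
\[
\partial_s\phi_\delta=\nu_\delta-1
\]
for $\delta=1/10$. For other $\delta$ we get a smooth odd solution by adding $\int_{-1/10}^s(\nu_\delta-\nu_{1/10})$ inside the squares.

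In each square, on the part $\delta\le\pm s\le1/10$, the function $s+\phi_\delta$ equals a function $\alpha_\pm(a)$ which depends on neither $s$ nor $\delta$. Oddness gives $\alpha_-(0)=-\alpha_+(0)$, and $\alpha_+(0)-\alpha_-(0)=\int\nu_\delta(0,s)\,ds>0$. Choose $a_0\in(0,1/10)$ and $s_0>0$ such that $\pm\alpha_\pm(a)>2s_0$ for $|a|\le a_0$, in all four squares.

Take a power $L^m$ whose expanding eigenvalue $\lambda$ exceeds $1/(10a_0)$, and then take $\delta<s_0/\lambda$. The map $h=\mathrm{Id}+\frac12\phi_\delta\,\partial_s$ preserves each stable line, and has derivative $(1+\nu_\delta)/2$ along it. It is therefore a diffeomorphism. Let $H$ be any of the four open rectangles $|a|<1/10$, $|s|<\delta$. Then $h(H)$ contains $\{|a|\le a_0,\ |s|\le s_0\}$, so $P=L^m\circ h$ satisfies $P(H)\supset\overline H$. Outside the rectangles, $DP$ has the required form in the frame $(\partial_a,\partial_s)$. Enlarge each $H$ slightly to a smooth symmetric disc which still satisfies $P(H)\supset\overline H$.

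The map $P$ commutes with $-\mathrm{Id}$. It descends to an orientation preserving homeomorphism of the sphere $\mathbb T^2/\{\pm\mathrm{Id}\}$, which is a diffeomorphism away from four points. Modify it inside the four discs to make it a diffeomorphism. Let $\Delta$ be the complement of one of the open discs, and $\mathcal R$ the complement of all four.
\end{proof}

On $\mathcal R$ we have $\|DP^n\|=O(\lambda^n)$ and $|\det DP^n|\asymp2^{-n}$. Also $|DP^nv|\asymp\lambda^n$ for unit vectors $v$ which are uniformly transverse to the second vector of the frame.

\subsection{Choosing $\varphi_{\sE}$ and $\varphi_{\sB}$}\label{sec:choice}

Let $d\ge3$ and $1\le u\le d-1$. Split the $d$ coordinates into classes $\cU$ and $\cV$, with $|\cU|=u$, so that $x$ and $y$ are in the same class. We can put them in $\cU$ if $u\ge2$, and in $\cV$ if $u=1$. Such a splitting does not exist when $(d,u)=(2,1)$.

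Each class contains a fibre coordinate. Choose one in each, $j_+\in\cU$ and $j_-\in\cV$, and let $\mathcal N$ have its non-zero entry in position $(j_+,j_-)$. Choose a permutation $\pi$ of the coordinates whose cycles are $\cU$ and $\cV$, with $\pi(x)=y$. Then $\pi$ is the transposition of $x$ and $y$ followed by a permutation of the fibre coordinates. Let $\Pi$ be a signed permutation matrix of determinant one representing the latter.

Let $\Lambda$ have entry $\kappa_+$ on the fibre coordinates in $\cU$, and $\kappa_-$ on those in $\cV$. Both numbers are small negative powers of $N$. Put
\begin{equation}\label{eq:rates}
\ell_y=3\log N,\qquad \ell_{j_+}=\log(\lambda\kappa_+^2),\qquad \ell_{j_-}=\log\frac{\kappa_-^2}{2\lambda},
\end{equation}
and $\ell_j=\log(\kappa_\pm^2/2)$ for the other coordinates, according to their class. Let $\gamma_+$ and $\gamma_-$ be the averages of $\ell_j$ over $\cU$ and over $\cV$. We choose first $\kappa_+$, then $\lambda$ and $P$, and then $\kappa_-$, so that
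\begin{equation}\label{eq:gap}
\gamma_+>0,\qquad \gamma_-<-5\log\Omega,\qquad\text{where }\Omega=3\lambda^2 .
\end{equation}

Let $W_{\sB}\subset\inte R_{\sB}\setminus T_{\sB}$ be a small homothetic copy of $\Delta\times[-1,1]^{d-3}$, with $\Delta$ in the $(j_+,j_-)$-plane. In addition to \eqref{eq:tame}, we prescribe the following.
\begin{itemize}
\item $\varphi_{\sE}$ maps $W_{\sS}$ and $W_{\sE}$ affinely into $\inte W_{\sE}$, with linear parts $\kappa_+\Pi$ and $\Lambda$ respectively.
\item $\varphi_{\sB}=P\times\frac12\mathrm{Id}$ on $W_{\sB}$.
\item $\varphi_{\sB}$ maps $W_{\sE}$, by a homothety with positive ratio, onto a small cube in the interior of $(\mathcal R\setminus P(\Delta))\times[-1,1]^{d-3}\subset W_{\sB}$. On this cube $\partial_{j_+}$ is transverse to the second vector of the frame.
\end{itemize}
The last condition is achieved by conjugating $P$ by a rotation. For small $\kappa_\pm$, the translations can be chosen so that the prescribed pieces have disjoint images. The fibre has dimension at least two, so the disc theorem extends these pieces to orientation preserving embeddings $\varphi_i:\Sigma\to\inte R_i$.

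\subsection{Computing the exponents}\label{sec:rates}

Fix $p\in X_{k_1}$, where $k_1\ge k_0$, and let $M_k$ be the derivative of the $k$-th cycle along its orbit. For $k>k_1$ this cycle starts with fibre coordinate in $W_{\sE}$. It consists of a homothety, $n_k-1$ applications of $P\times\frac12\mathrm{Id}$, the shear $\mathrm{Id}+\theta_k\mathcal N$, then $2n_k+O(k)$ diagonal contractions, the exchange of $x$ and $y$, the map $\kappa_+\Pi$, and $O(k)$ more diagonal contractions. Except at the exchange, the height is stretched by $N$ at every step. Hence
\[
M_k=L_kG_k ,
\]
where $L_k$ is a monomial matrix with permutation $\pi$. The matrix $G_k$ equals $(\mathrm{Id}+\theta_k\mathcal N)DP^{n_k-1}$ on the $(j_+,j_-)$-plane and the identity on the other coordinates. Let $g_k$ be its $(j_+,j_+)$ entry.

The unstable direction of $P$ turns in the plane, so $g_k$ could be small. The shears are there to prevent this.

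\begin{lem}\label{lem:angle}
The $\theta_k$ can be chosen so that $|g_k|=\lambda^{n_k}e^{o(n_k)}$ for every $k_1$ and almost every $p\in X_{k_1}$.
\end{lem}

\begin{proof}
Choose the $\theta_k$ independently and uniformly in $[0,N^{-k^2}]$, and fix $p$. The vector $v=DP^{n_k-1}\partial_{j_+}$ depends only on the $\theta_i$ with $i<k$, and $|v|\asymp\lambda^{n_k}$. We have $g_k=v_{j_+}+\theta_kv_{j_-}$. If $|v_{j_+}|\ge|v_{j_-}|$, then $|g_k|\ge|v|/2$. Otherwise the conditional probability that $|g_k|<N^{-2k^2}|v|$ is at most $2N^{-k^2}$. Since $k^2=o(n_k)$, the Borel--Cantelli lemma gives the conclusion for $p$ almost surely. Now apply Fubini's theorem.
\end{proof}

Fix such $\theta_k$ and $p$. Let $U_k$ be the diagonal matrix with entries $g_k$ at $j_+$, $\det G_k/g_k$ at $j_-$, and $1$ elsewhere. Put $H_k=U_k^{-1}G_k$. Its non-trivial $2\times2$ block has determinant one and first entry one. It follows that, for large $k$,
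\begin{equation}\label{eq:H}
(H_k)_{\cU\cU}=\mathrm{Id},\qquad (H_k^{-1})_{\cV\cV}=\mathrm{Id},\qquad \|H_k^{\pm1}\|,\ \|(H_k^{T})^{\pm1}\|\le\Omega^{n_k}.
\end{equation}
By the description of the cycle and \eqref{eq:rates}, $L_kU_k$ sends $\partial_j$ to $\pm e^{(\ell_j+o(1))n_k}\partial_{\pi(j)}$.

We now rescale to equalize the rates within each class. The classes are the cycles of $\pi$, so there are numbers $s_j$, with $s_{j_+}=s_{j_-}=0$, such that $\ell_j+s_{\pi(j)}-s_j$ equals $\gamma_+$ on $\cU$ and $\gamma_-$ on $\cV$. The matrix $Z_k=\operatorname{diag}(e^{n_ks_j})$ commutes with $H_k$. Therefore
\[
Z_{k+1}M_kZ_k^{-1}=O_kH_k,\qquad\text{where }O_k=Z_{k+1}L_kU_kZ_k^{-1}.
\]
The matrix $O_k$ preserves $\R^{\cU}$ and $\R^{\cV}$. Since $n_{k+1}/n_k\to1$, it multiplies all lengths in these spaces by $e^{(\gamma_++o(1))n_k}$ and $e^{(\gamma_-+o(1))n_k}$ respectively.

Consider the cones $\mathcal C_k=\{v:|v_{\cV}|\le\Omega^{-2n_k}|v_{\cU}|\}$. For $v\in\mathcal C_k$, \eqref{eq:H} gives
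\[
|(H_kv)_{\cU}-v_{\cU}|\le\Omega^{-n_k}|v|,\qquad |(H_kv)_{\cV}|\le\Omega^{n_k}|v| .
\]
By \eqref{eq:gap}, there is $k_2$ such that $O_kH_k\,\mathcal C_k\subset\mathcal C_{k+1}$ for $k\ge k_2$. Moreover $|O_kH_kv|=e^{(\gamma_++o(1))n_k}|v|$, uniformly on $\mathcal C_k$. Let
\[
\mathcal M_k=(O_kH_k)\cdots(O_{k_2}H_{k_2}),\qquad \bar n_k=n_{k_2}+\dots+n_k .
\]
The cone $\mathcal C_{k_2}$ contains $\R^{\cU}$, which bounds $\sigma_u(\mathcal M_k)$ from below. It also contains a basis of $\R^d$, which bounds $\sigma_1(\mathcal M_k)$ from above. Thus
\[
\sigma_i(\mathcal M_k)=e^{(\gamma_++o(1))\bar n_k}\qquad(1\le i\le u).
\]
By \eqref{eq:H}, the same argument applies to the inverse transposes, with $\cU$ and $\cV$ exchanged and with rates $-\gamma_-$ and $-\gamma_+$. It gives $\sigma_i(\mathcal M_k)=e^{(\gamma_-+o(1))\bar n_k}$ for $i>u$.

Any time in the $k$-th cycle is $(3+o(1))\bar n_k$. The rescaling and an incomplete cycle change singular values by factors $e^{O(n_k)}$, and $n_k=o(\bar n_k)$. So the exponents of $p$ are $\gamma_+/3>0$, with multiplicity $u$, and $\gamma_-/3<0$, with multiplicity $d-u$. This proves the assertion about embeddings.

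\subsection{Concluding the proof of Theorem \ref{thm:exponents}}\label{sec:noninv}

The cases $u=d$ and $(d,u)=(2,1)$ remain. Take $\Lambda=\kappa\,\mathrm{Id}$ and $\mathcal N=0$, and let $\pi$ be a $d$-cycle with $\pi(x)=y$. Prescribe $\varphi_{\sE}$ as in Section~\ref{sec:choice}, with $\kappa_+=\kappa$. Choose an integer $\lambda$ such that
\begin{equation}\label{eq:degree}
\Theta:=\lambda\,\kappa^2N^3(\kappa^2/2)^{d-2}>1,
\end{equation}
and let $P$ now be the Chebyshev polynomial, $P(\cos\alpha)=\cos\lambda\alpha$. Let $W_{\sB}\subset\inte R_{\sB}\setminus T_{\sB}$ be a small homothetic copy of $\Sigma$, on which $\varphi_{\sB}(x,z)=(P(x),z/2)$. Let $\varphi_{\sB}$ map $W_{\sE}$ into $\inte W_{\sB}$ by a homothety, and impose \eqref{eq:tame}. The targets are convex, so these prescriptions extend to smooth maps $\varphi_i:\Sigma\to\inte R_i$. By transversality, their Jacobians can be made almost everywhere non-zero.

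If $u=d$, keep $m_k=n_k$. If $(d,u)=(2,1)$, take $m_k=n_k$ for even $k$ and $m_k=k^2$ for odd $k$.

Fix $p\in X_{k_1}$. After the first cycle the coordinates evolve separately and are permuted by $\pi$, so $M_k$ is monomial. Its only non-constant factor is
\[
|(P^{m_k-1})'(\cos\alpha_k)|=\lambda^{m_k-1}\,\frac{|\sin(\lambda^{m_k-1}\alpha_k)|}{|\sin\alpha_k|}.
\]
Here $\cos\alpha_k$ is the $x$-coordinate on entering $W_{\sB}$. It lies in a fixed compact subset of $(-1,1)$.

Choose the numbers $t_{w_k}(b_k)$, for $k>k_0$, independently and uniformly in $[-\frac18,\frac18]$. For large $k$, the coordinate which is $x$ in cycle $k$ was the height in cycle $k'=k-d+1$. It has since spent $d-2$ cycles among the $z$-coordinates. With the other parameters fixed, $\cos\alpha_k$ is therefore an affine function of $t_{w_{k'}}(b_{k'})$. The modulus of its slope is $e^{O(k)}$ if $d=2$, and $(\kappa^2/2)^{(d-2)n_k}e^{o(n_k)}$ if $d\ge3$.

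In both cases this modulus times $\lambda^{m_k-1}$ tends to infinity. For $d\geq3$ this follows from \eqref{eq:degree} and $\kappa^2N^3<1$. Hence the probability that $|\sin(\lambda^{m_k-1}\alpha_k)|<k^{-2}$ is $O(k^{-2})$. By the Borel--Cantelli lemma and Fubini's theorem, we can fix the $b_k$ so that the displayed derivative is $\lambda^{m_k}e^{o(n_k)}$, for every $k_1$ and almost every $p$.

It remains to multiply the monomial matrices. If $u=d$, each coordinate takes each role once in $d$ cycles. All the exponents are then equal to $\frac1{3d}\log\Theta>0$. If $(d,u)=(2,1)$, one coordinate is $x$ in the even cycles and the other is $x$ in the odd cycles. The exponents are then
\[
\tfrac16\log(\lambda\kappa^2N^3)>0\qquad\text{and}\qquad\tfrac12\log(\kappa N)<0 .
\]
This completes the proof. \qed

\end{document}
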